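\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[centering,height=220mm,width=150mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\renewcommand{\labelenumi}{(\roman{enumi})}
\def\bbR{\mathbb{R}}
\def\bbZ{\mathbb{Z}}

\begin{document}

\title{The Optimal Range of Inhomogeneous Strichartz Estimates for Dispersive
Families and Non-Elliptic Schr\"odinger Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In [D. Foschi, Inhomogeneous Strichartz estimates, J. Hyperbolic Differ. Equ.,
2(1):1--24, 2005], the inequality
\[
 \Big\|\int_{-\infty}^t U(t)U(s)^*F(s)\,ds\Big\|_{L^q_tL^r_x}
 \lesssim \|F\|_{L^{\tilde q'}_tL^{\tilde r'}_x}
\]
was investigated for operators $U(t)$ that obey an energy estimate and a
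dispersive estimate with decay $|t-s|^{-\sigma}$. The optimal range of exponents
was left open. We determine this range for every $\sigma>0$, all endpoints
included. On the line $1/q+1/\tilde q=1$, the restrictions $q\le r$ and
$\tilde q\le\tilde r$ in the earlier results can be dropped. The conditions of
Foschi and Vilela relating $r$ to $\tilde r$, on the other hand, are necessary.
For $\sigma=n/2$ with $n\ge2$, every non-elliptic Schr\"odinger group on
$\bbR^n$ has exactly the same range. This gives the complete list of
inhomogeneous Strichartz estimates for these equations in all dimensions.
\end{abstract}

\section{Introduction and the Main Results}

Inhomogeneous Strichartz estimates control the Duhamel term of a dispersive
equation in mixed-norm Lebesgue spaces. Keel and Tao \cite{KT} placed them in
the following framework. Let $(X,\mu)$ be a $\sigma$-finite measure space and
$H$ a Hilbert space. Given a number $\sigma>0$, we call a strongly measurable
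family of operators $U(t):H\to L^2(X)$, $t\in\bbR$, \emph{$\sigma$-dispersive} if
\begin{equation}\label{eq:disp}
 \|U(t)f\|_{L^2}\lesssim\|f\|_H,\qquad
 \|U(t)U(s)^*g\|_{L^\infty}\lesssim|t-s|^{-\sigma}\|g\|_{L^1}
\end{equation}
for all $f\in H$, $g\in L^1\cap L^2$ and $t\ne s$. Put
\[
 TF(t)=\int_{-\infty}^tU(t)U(s)^*F(s)\,ds,\qquad F\in L^1_tL^2_x .
\]
The problem is to find all $1\le q,r,\tilde q,\tilde r\le\infty$ for which
\begin{equation}\label{eq:S}
 \|TF\|_{L^q_tL^r_x}\lesssim\|F\|_{L^{\tilde q'}_tL^{\tilde r'}_x}.
\end{equation}
Throughout the paper we write
\[
 a=\frac1r,\qquad b=\frac1{\tilde r},\qquad
 \alpha=\frac1q,\qquad\beta=\frac1{\tilde q}.
\]

Keel and Tao proved (\ref{eq:S}) for admissible pairs. That other pairs can
occur was known from the work of Cazenave and Weissler \cite{CW} and Kato
\cite{Kato}. Foschi \cite{Foschi} set out to find the optimal range. He called
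$(q,r)$ acceptable if $0<\alpha<\sigma(1-2a)$ or $(q,r)=(\infty,2)$. For two
acceptable pairs with $\alpha+\beta=\sigma(1-a-b)$, he proved (\ref{eq:S}) in
each of the following cases:
\begin{itemize}
\item $\sigma<1$, or $\sigma=1$ and $r,\tilde r<\infty$;
\item $\sigma>1$, $\alpha+\beta<1$, $(\sigma-1)a\le\sigma b$ and
      $(\sigma-1)b\le\sigma a$;
\item $\sigma>1$, $\alpha+\beta=1$, $(\sigma-1)a<\sigma b$,
      $(\sigma-1)b<\sigma a$, $q\le r$ and $\tilde q\le\tilde r$.
\end{itemize}
Vilela \cite{Vilela} obtained similar results for $e^{it\Delta}$ independently,
and Taggart \cite{Taggart} extended them to interpolation couples. We refer to
\cite{Beceanu,BCL,Koh,KS} for later developments.

The necessary conditions found in these papers do not match the sufficient
ones; see \cite[Section 6]{Taggart} for the gap in the abstract setting. Two
main questions remained. Are the inequalities between $a$ and $b$ needed? Are
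the restrictions $q\le r$ and $\tilde q\le\tilde r$ needed? The following
theorem answers both, and it decides every endpoint.

\begin{Theorem}\label{thm:main}
Let $\sigma>0$ and $1\le q,r,\tilde q,\tilde r\le\infty$. The estimate
(\ref{eq:S}) holds for every $\sigma$-dispersive family if and only if the four
conditions below hold.
\begin{enumerate}
\item $\alpha+\beta=\sigma(1-a-b)\le1$.
\item Either $\alpha<\sigma(1-2a)$ or $(\alpha,a)=(0,1/2)$. Likewise, either
      $\beta<\sigma(1-2b)$ or $(\beta,b)=(0,1/2)$.
\item $(\sigma-1)a\le\sigma b$ and $(\sigma-1)b\le\sigma a$. Both inequalities
      are strict when $\sigma=1$ or $\alpha+\beta=1$.
\item If $\alpha=0$, then $a+\beta\le1$. If $\beta=0$, then $b+\alpha\le1$.
\end{enumerate}
Moreover, for each $\sigma$ there is a single $\sigma$-dispersive, strongly
continuous unitary group for which (\ref{eq:S}) fails whenever one of these
conditions fails.
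\end{Theorem}

When $\sigma=n/2$ with $n\ge2$, the extremal group can be taken to be a
classical one. Write $x=(x',x'')\in\bbR^k\times\bbR^{n-k}$ and set
\begin{equation}\label{eq:P}
 P=\Delta_{x'}-\Delta_{x''},\qquad Q(x)=|x'|^2-|x''|^2,\qquad U(t)=e^{itP}.
\end{equation}
This group is $(n/2)$-dispersive. For $1\le k\le n-1$ it solves the
non-elliptic Schr\"odinger equation, which arises in the theory of water waves
\cite{GS}.

\begin{Theorem}\label{thm:nonelliptic}
Let $n\ge2$ and $1\le k\le n-1$, and let $U(t)$ be given by (\ref{eq:P}). Then
(\ref{eq:S}) holds if and only if conditions (i)--(iv) of
Theorem~\ref{thm:main} hold with $\sigma=n/2$.
\end{Theorem}

The closest earlier result is stationary. Jeong, Kwon and Lee \cite{JKL}
determined the range of uniform Sobolev inequalities for non-elliptic second
order operators. Their condition on $(a,b)$ is the one that (i) and (iii) give
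when $\alpha+\beta=1$.

Theorem~\ref{thm:main} also gives new estimates for the usual Schr\"odinger
equation.

\begin{Corollary}\label{cor:elliptic}
Let $n\ge3$, $U(t)=e^{it\Delta}$, $(n-2)a<nb$ and $(n-2)b<na$. Then
(\ref{eq:S}) holds if and only if (i), (ii) and (iv) hold with $\sigma=n/2$. In
particular, for every $1<q<\infty$,
\[
 \Big\|\int_{-\infty}^te^{i(t-s)\Delta}F(s)\,ds\Big\|_{L^q_tL^{2n/(n-2)}_x}
 \lesssim\|F\|_{L^q_tL^{2n/(n+2)}_x}.
\]
\end{Corollary}

The results of \cite{Foschi} give the last inequality for
$2n/(n+2)\le q\le2n/(n-2)$. We make no claim about $e^{it\Delta}$ outside the
region of Corollary~\ref{cor:elliptic}. There the elliptic equation behaves
differently: Koh and Seo \cite{KS} proved estimates for it at the corner points
that (iii) excludes.

The proofs rest on two ideas. The first has a parallel in the work of Chen and Sun
\cite{CS} on fractional integrals in mixed-norm spaces. They met the borderline
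case in which an outer variable gains no integrability. They bounded the
convolution in that variable by the Hardy--Littlewood maximal function, and then
interpolated in an inner variable, where there is a gain. When $\alpha+\beta=1$,
the operator $T$ is of this kind, with $t$ as the outer variable and $x$ as the
inner one. The bilinear interpolation of \cite{KT,Foschi} ties the Lorentz index
in $x$ to the exponent in $t$, and this is the source of the restrictions
$q\le r$ and $\tilde q\le\tilde r$. We take the maximal function in $t$ first,
separately on each level set in $x$. We then sum over the levels at each fixed
time and apply the Fefferman--Stein inequality.

The second idea concerns (iii). Condition (\ref{eq:disp}) allows the wave
emitted by a point source to have size $t^{-\sigma}$ on a set of measure
$t^{2\sigma-1}$, and to stay there without oscillating for a time comparable
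to $t$. A constant source then accumulates on that set. For (\ref{eq:P}) this
happens near the cone $Q=0$. For general $\sigma$ we produce it from the
translation group of the line.

The new parts of Theorem~\ref{thm:main} are the necessity of (iii) and the
sufficiency for $\alpha+\beta=1$. The necessity of (i) and (ii) is known
\cite{Foschi,Taggart,Vilela}. Estimates with $q=\infty$ and $r>2$ go back to
\cite{Kato}; see also \cite{Ovcharov} for the kinetic transport equation. We
prove these parts too, so that the classification is self-contained. The
decomposition into level sets and the perturbation of both spatial exponents
come from \cite{KT}. Another proof of the endpoint estimates of \cite{KT} has
recently appeared in \cite{Hadama}. We have not compared it in detail with our
argument, and we claim no priority for the use of vector-valued maximal
estimates at that endpoint.

Section 2 collects the tools. Section 3 treats the groups (\ref{eq:P}) and
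proves the necessity in Theorem~\ref{thm:nonelliptic} and
Corollary~\ref{cor:elliptic}. Section 4 proves Theorem~\ref{thm:main}, which
contains the sufficiency in both of them.

\section{Preliminary Results}

\subsection{Homogeneous Estimates and Maximal Functions}

We use two published theorems. The first is part of \cite[Theorem 1.2]{KT}.

\begin{Proposition}\label{prop:KT}
Let $U(t)$ be $\sigma$-dispersive. Suppose that $0\le b_0\le1/2$,
$\beta_0=\sigma(1/2-b_0)\le1/2$ and $(\sigma,b_0)\ne(1,0)$. Then
\[
 \Big\|\int_{\bbR}U(s)^*F(s)\,ds\Big\|_H
 \lesssim\|F\|_{L^{1/(1-\beta_0)}_tL^{1/(1-b_0)}_x}.
\]
\end{Proposition}

Let $M$ be the Hardy--Littlewood maximal operator on $\bbR$, and put
$M_p\varphi=(M|\varphi|^p)^{1/p}$. The second theorem is the inequality of
Fefferman and Stein \cite{FS}, applied to $|\varphi_m|^p$.

\begin{Proposition}\label{prop:FS}
If $1\le p<\min\{2,u\}$ and $u<\infty$, then
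\[
 \Big\|\Big(\sum_m|M_p\varphi_m|^2\Big)^{1/2}\Big\|_{L^u(\bbR)}
 \lesssim\Big\|\Big(\sum_m|\varphi_m|^2\Big)^{1/2}\Big\|_{L^u(\bbR)}.
\]
\end{Proposition}

\subsection{Duality and a Local Estimate}

The adjoint of $T$ is $T^*G(s)=\int_s^\infty U(s)U(t)^*G(t)\,dt$. After a
reflection of time, this is the operator $T$ of the family $U(-t)$, which is
again $\sigma$-dispersive. Hence (\ref{eq:S}) for $U(t)$ is equivalent to
(\ref{eq:S}) for $U(-t)$ with $(a,\alpha)$ and $(b,\beta)$ interchanged.
Conditions (i)--(iv) are invariant under this interchange. Under (i), we also
have
\begin{equation}\label{eq:acc}
 \alpha<\sigma(1-2a)\iff\beta>\sigma(a-b),\qquad
 \beta<\sigma(1-2b)\iff\alpha>\sigma(b-a).
\end{equation}

We write $T=\sum_{j\in\bbZ}T_j$, where
\[
 T_jF(t)=\int_{I_j(t)}U(t)U(s)^*F(s)\,ds,\qquad I_j(t)=[t-2^{j+1},t-2^j].
\]
The next lemma is a fixed-time form of the local estimates in
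\cite{Foschi,Vilela}.

\begin{Lemma}\label{lem:local}
Let $0\le b\le a\le1/2$ and $\sigma(a-b)\le a$. If $\sigma=1$, assume also that
$b>0$. Let $1\le p<\infty$ and $1/p\le1-\sigma(a-b)$. Then, uniformly in $t$
and $j$,
\[
 \|T_jF(t)\|_{L^{1/a}}\lesssim2^{j(1-\sigma(1-a-b))}
 \Big(2^{-j}\int_{I_j(t)}\|F(s)\|_{L^{1/(1-b)}}^p\,ds\Big)^{1/p}.
\]
\end{Lemma}

\begin{proof}
By H\"older's inequality we may assume that $1/p=1-\sigma(a-b)$. By
(\ref{eq:disp}), the map $F\mapsto T_jF(t)$ has norm $O(2^{-j\sigma})$ from
$L^1(I_j(t);L^1)$ to $L^\infty$. This settles the case $a=0$.

For $a>0$, put $b_0=b/(2a)$ and $\beta_0=\sigma(a-b)/(2a)$. These numbers
satisfy the hypotheses of Proposition~\ref{prop:KT}. So the same map has norm
$O(1)$ from $L^{1/(1-\beta_0)}(I_j(t);L^{1/(1-b_0)})$ to $L^2$. Apply the
Riesz--Thorin theorem for mixed norms \cite{BP}, with weight $2a$ on the second
bound. We obtain the norm $O(2^{-j\sigma(1-2a)})$ from
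$L^p(I_j(t);L^{1/(1-b)})$ to $L^{1/a}$. It remains to note that
$1/p-\sigma(1-2a)=1-\sigma(1-a-b)$.
\end{proof}

\subsection{Two Elementary Lemmas}

The first lemma is the level set decomposition of \cite{KT}. We denote the
decreasing rearrangement of $|g|$ by $g^*$.

\begin{Lemma}\label{lem:level}
Let $0\le b\le1/2$, and let $g$ be a simple function on $X$ whose support has
finite measure. For $m\in\bbZ$, put
\[
 g_m=g\,\chi_{\{g^*(2^m)<|g|\le g^*(2^{m-1})\}},\qquad
 c_m=2^{m(1-b)}g^*(2^{m-1}).
\]
Then $g=\sum_mg_m$ is a finite sum, and for $0\le b_1<1$,
\[
 \|g_m\|_{L^{1/(1-b_1)}}\le2^{m(b-b_1)}c_m,\qquad
 \|c\|_{\ell^2}\le\|c\|_{\ell^{1/(1-b)}}\lesssim\|g\|_{L^{1/(1-b)}}.
\]
\end{Lemma}

\begin{proof}
Each non-zero value that $|g|$ takes on a set of positive measure lies in
exactly one of the intervals $(g^*(2^m),g^*(2^{m-1})]$. The function $g_m$ is
bounded by $g^*(2^{m-1})$, and its support has measure at most $2^m$. This gives
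the first inequality. For $u=1/(1-b)\le2$ we have
$c_m^u\le4\int_{2^{m-2}}^{2^{m-1}}(g^*)^u$, which gives the second.
\end{proof}

The second lemma is the common last step of our two counterexamples for (iii).

\begin{Lemma}\label{lem:kappa}
Let $\sigma>1$, assume (i), and put $\kappa=(2\sigma-1)a+1-\sigma$. Suppose that
for some $j_0$ and all large integers $N$,
\begin{equation}\label{eq:kappa}
 \big\|(2^{j\kappa})_{j_0\le j\le N-j_0}\big\|_{\ell^r}
 \lesssim2^{N(1-\alpha-\beta)}.
\end{equation}
Then $(\sigma-1)a\le\sigma b$, and the inequality is strict if
$\alpha+\beta=1$.
\end{Lemma}

\begin{proof}
By (i), $\kappa-(1-\alpha-\beta)=(\sigma-1)a-\sigma b$. The term $j=N-j_0$ shows
that this number is not positive. If it vanishes and $\alpha+\beta=1$, then
$\kappa=0$, so $a=(\sigma-1)/(2\sigma-1)>0$. In that case (\ref{eq:kappa}) says
that $N^a\lesssim1$, which is false.
\end{proof}

\section{The Non-Elliptic Schr\"odinger Equation}

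In this section $U(t)$ is given by (\ref{eq:P}), $\sigma=n/2$, and (\ref{eq:S})
is assumed to hold. We deduce (i)--(iv). Complex conjugation turns $U(-t)$ into
$U(t)$. By duality, it is therefore enough to prove (i) and the first half of
each of (ii), (iii) and (iv).

Parts (P1)--(P3) below are valid for all $0\le k\le n$. So they also prove the
necessity in Corollary~\ref{cor:elliptic}.

Let $\phi(x)=e^{-|x|^2/4}$. The formula for the heat semigroup at imaginary
times gives
\begin{equation}\label{eq:gauss}
 U(s)\phi(x)=(1+s^2)^{-n/4}
 \exp\Big(\frac{i(n-2k)}2\arctan s-\frac{|x|^2-isQ(x)}{4(1+s^2)}\Big).
\end{equation}
In particular,
\begin{equation}\label{eq:gnorm}
 \|U(s)\phi\|_{L^u}\approx(1+|s|)^{-\sigma(1-2/u)},\qquad1\le u\le\infty.
\end{equation}

\medskip
(P1) Condition (i).

Fix a non-zero function $\zeta\in C_c^\infty(\bbR)$. For $L\ge\ell>0$, let
$w(t,x)=\zeta(t/L)\phi(\ell^{-1/2}x)$ and $F=\partial_tw-iPw$. Then $TF=w$, and
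(\ref{eq:S}) gives
$L^\alpha\ell^{\sigma a}\lesssim\ell^{-1}L^{1-\beta}\ell^{\sigma(1-b)}$. That is,
\begin{equation}\label{eq:scale}
 \ell^{1-\sigma(1-a-b)}\lesssim L^{1-\alpha-\beta}.
\end{equation}
Taking $L=2\ell$ and letting $\ell$ tend to $0$ and to $\infty$, we get the
equality in (i). Taking $\ell=1$ and $L\to\infty$, we get the inequality.

\medskip
(P2) Condition (ii).

Let $F(s)=\chi_{[0,1]}(s)U(s)\phi$. Then $TF(t)=U(t)\phi$ for $t\ge1$. By
(\ref{eq:gnorm}), the function $t^{-\sigma(1-2a)}$ belongs to $L^q(1,\infty)$.
This is the first half of (ii).

\medskip
(P3) Condition (iv).

Suppose that $\alpha=0$, so that $\beta=\sigma(1-a-b)$. By (i) we may assume
that $a>0$. Put $\phi_j(x)=2^{-j\sigma a}\phi(2^{-j/2}x)$. Define
\[
 F(s)=2^{-j}U(s)\phi_j\qquad\text{for }-2^{j+1}\le s<-2^j,\quad1\le j\le N,
\]
and let $F(s)=0$ for all other $s$. By (\ref{eq:gnorm}) and scaling,
$\|F(s)\|_{L^{\tilde r'}}\approx2^{j(\beta-1)}$ on the $j$-th interval. Hence
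$\|F\|_{L^{\tilde q'}L^{\tilde r'}}\approx N^{1-\beta}$.

For $t\ge-2$ we have $TF(t)=U(t)\sum_j\phi_j$, which is continuous in $t$ with
values in $L^r$. The functions $\phi_j$ are positive and have the same $L^r$
norm. Therefore
\[
 \|TF\|_{L^\infty L^r}\ge\Big\|\sum_{j=1}^N\phi_j\Big\|_{L^r}
 \ge\Big(\sum_{j=1}^N\|\phi_j\|_{L^r}^r\Big)^{1/r}\approx N^a.
\]
Letting $N\to\infty$, we get $a\le1-\beta$.

\medskip
From now on $1\le k\le n-1$. We test with the constant source
\[
 F_L(s)=\chi_{[0,L]}(s)\phi,\qquad
 \|F_L\|_{L^{\tilde q'}L^{\tilde r'}}\approx L^{1-\beta}.
\]

(P4) Condition (iii) for $n\ge3$.

For $0<t\le L$ we have $TF_L(t)=\int_0^tU(s)\phi\,ds$. Let $R=|x|$. Substitute
$s=R\tau$ in (\ref{eq:gauss}) and write $\rho=(R^{-2}+\tau^2)^{1/2}$. This gives
\[
 R^{\sigma-1}TF_L(t,x)=\int_0^{t/R}\rho^{-\sigma}
 \exp\Big(\frac{i(n-2k)}2\arctan(R\tau)
 -\frac{1-i\tau Q(x)/R}{4\rho^2}\Big)\,d\tau.
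\]
The modulus of the integrand is
$\rho^{-\sigma}e^{-1/(4\rho^2)}\lesssim\min\{1,\tau^{-\sigma}\}$. This bound is
integrable on $(0,\infty)$ because $\sigma>1$. Let $R\to\infty$, $t/R\to\infty$
and $Q(x)/R\to0$. By dominated convergence, the integral tends to
\[
 e^{i(n-2k)\pi/4}\int_0^\infty\tau^{-\sigma}e^{-1/(4\tau^2)}\,d\tau\ne0.
\]
Hence there is a number $R_0$, depending only on $n$ and $k$, such that
\begin{equation}\label{eq:cone}
 |TF_L(t,x)|\gtrsim|x|^{1-\sigma}\qquad\text{if }\ t\le L,\quad
 R_0\le|x|\le t/R_0,\quad|Q(x)|\le|x|/R_0.
\end{equation}

We may assume that $R_0\ge1$. For $j\ge1$, consider the disjoint sets
\[
 \Gamma_j=\Big\{x:\ 2^j\le|x'|<2^{j+1},\
 \big||x''|-|x'|\big|\le\frac1{2R_0}\Big\}.
\]
On $\Gamma_j$ we have $|x|\approx2^j$ and $|Q(x)|\le|x|/R_0$. Also
$|\Gamma_j|\approx2^{jk}2^{j(n-k-1)}=2^{j(2\sigma-1)}$.

Take $L=2^N$ and fix a large $j_0$. Then (\ref{eq:cone}) applies on
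$[L/2,L]\times\Gamma_j$ for $j_0\le j\le N-j_0$. For $t\in[L/2,L]$ and these $j$,
\[
 \|TF_L(t)\|_{L^r(\Gamma_j)}\gtrsim2^{j(1-\sigma)}2^{j(2\sigma-1)a}=2^{j\kappa}.
\]
So (\ref{eq:S}) implies (\ref{eq:kappa}), and Lemma~\ref{lem:kappa} gives the
first half of (iii).

\medskip
(P5) Condition (iii) for $n=2$.

Here $\sigma=k=1$, and we have to show that $b>0$. Suppose that $b=0$. By (i),
$1-\beta=a+\alpha$, so
\begin{equation}\label{eq:two}
 \|TF_L\|_{L^qL^r}\lesssim L^{a+\alpha}.
\end{equation}
There are two cases.

(A1) $a>0$. For large $L$, let
\[
 \Omega=\big\{(x',x''):\ L^{1/2}\le x'\le L/2,\ 0\le x'-x''\le L/(2x')\big\}.
\]
Then $|\Omega|\approx L\log L$. On $\Omega$ we have $|x|\le L$ and
$0\le Q(x)\le L$. By (\ref{eq:gauss}), for $x\in\Omega$ and $L\le s\le3L$ the
number $U(s)\phi(x)$ has modulus comparable to $1/L$ and argument in $[0,1/4]$.
For $2L\le t\le3L$ it follows that
\[
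 |TF_L(t,x)|=\Big|\int_{t-L}^tU(s)\phi(x)\,ds\Big|\gtrsim1,\qquad x\in\Omega.
\]
Thus $\|TF_L\|_{L^qL^r}\gtrsim L^\alpha(L\log L)^a$, contrary to (\ref{eq:two}).

(A2) $a=0$. For $|x|\le1$ and $s\ge0$, (\ref{eq:gauss}) gives
$\operatorname{Re}U(s)\phi(x)\gtrsim(1+s)^{-1}$. Hence
$|TF_L(t,x)|\gtrsim\log L$ for $|x|\le1$ and $L/2\le t\le L$. Thus
$\|TF_L\|_{L^qL^\infty}\gtrsim L^\alpha\log L$, again contrary to
(\ref{eq:two}).

\medskip
The necessity in Theorem~\ref{thm:nonelliptic} is proved. \hfill$\Box$

\section{General Dispersive Families}

We begin with a way of constructing dispersive groups with prescribed matrix
entries.

\begin{Lemma}\label{lem:model}
Let $e_0,\ldots,e_N\in L^2(\bbR)$ be real, orthonormal and compactly supported.
Let $m_0,\ldots,m_N>0$, and put $k_{ij}(t)=\int e_j(y-t)e_i(y)\,dy$. Suppose that
\begin{equation}\label{eq:model}
 |k_{ij}(t)|\le2^\sigma(m_im_j)^{1/2}|t|^{-\sigma},\qquad t\ne0,
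\end{equation}
for $0\le i,j\le N$. Then there are a measure $\mu$ on $\{0,1,2,\ldots\}$ and a
strongly continuous unitary group $U(t)$ on $L^2(\mu)$ with
$\|U(t)\|_{L^1\to L^\infty}\le2^\sigma|t|^{-\sigma}$ and the following property.
For $0\le i,j\le N$ we have $\mu(\{i\})=m_i$, and the kernel of $U(t)$ with
respect to $\mu$ equals $(m_im_j)^{-1/2}k_{ij}(t)$ at $(i,j)$.
\end{Lemma}

\begin{proof}
By the Gram--Schmidt process, extend the given functions to an orthonormal basis
$(e_i)_{i\ge0}$ of real, compactly supported functions. Say $e_i$ is supported
in $[-R_i,R_i]$. Then $|k_{ij}|\le1$, and $k_{ij}(t)=0$ for $|t|>R_i+R_j$.
Choose $m_{N+1},m_{N+2},\ldots$ in turn, so large that
$(m_im_j)^{1/2}\ge(R_i+R_j)^\sigma$ for $i>N$ and $j\le i$. Then
(\ref{eq:model}) holds for all $i$ and $j$.

Put $\mu(\{i\})=m_i$ and $Wg=\sum_im_i^{1/2}g(i)e_i$. The map
$W:L^2(\mu)\to L^2(\bbR)$ is unitary. Let $U(t)=W^{-1}\tau_tW$, where
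$\tau_tf=f(\cdot-t)$. The kernel of $U(t)$ is $(m_im_j)^{-1/2}k_{ij}(t)$, and
its supremum is the norm from $L^1$ to $L^\infty$.
\end{proof}

Suppose that (\ref{eq:S}) holds for such a group, and let
$k_{ij}^+=k_{ij}\chi_{(0,\infty)}$. Testing with
$F(s)=f(s)m_0^{-1/2}\chi_{\{0\}}$ gives
\begin{equation}\label{eq:test}
 \Big\|\big\|\big(m_i^{a-1/2}\,k_{i0}^+*f(t)\big)_{0\le i\le N}\big\|_{\ell^r}
 \Big\|_{L^q_t}\lesssim m_0^{1/2-b}\|f\|_{L^{\tilde q'}}.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:main}: The Necessity}

For $\sigma=1$, the group (\ref{eq:P}) with $n=2$ and $k=1$ has the required
property by Section 3. So let $\sigma\ne1$. We apply Lemma~\ref{lem:model} to
three countable collections of data.

\medskip
(M1) A single function $e_0=\ell^{-1/2}\chi_{[0,\ell)}$ with $m_0=\ell^\sigma$,
where $\ell\in2^{\bbZ}$. Here $k_{00}(t)=(1-|t|/\ell)_+$, so (\ref{eq:model})
holds.

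(M2) The functions $e_i=\chi_{[i,i+1)}$ with $m_i=(1+i)^{2\sigma}$,
$0\le i\le N$, where $N\ge1$. Here $k_{ij}(t)=(1-|t-i+j|)_+$. Since
$1+|i-j|\le(1+i)(1+j)$, (\ref{eq:model}) holds.

(M3) Only for $\sigma>1$: the functions $e_i=2^{-i/2}\chi_{[2^i,2^{i+1})}$ with
$m_i=2^{(2\sigma-1)i}$, $0\le i\le N$, where $N\ge1$. For $j\le i$, the
function $k_{ij}$ vanishes when $|t|\ge2^{i+1}$, and
\[
 0\le k_{ij}\le\|e_j\|_{L^1}\|e_i\|_{L^\infty}=2^{(j-i)/2}
 \le2^{(\sigma-1/2)j-i/2}=(m_im_j)^{1/2}2^{-i\sigma}.
\]
Since $k_{ji}(t)=k_{ij}(-t)$, (\ref{eq:model}) holds.

\medskip
Let $U(t)$ be the direct sum of all these groups and of their time reversals. It
acts on $L^2$ of the disjoint union of the measure spaces. It is a strongly
continuous unitary group. It is $\sigma$-dispersive, because the $L^1\to L^\infty$
norm of a direct sum is the supremum of the norms of the summands.

Assume that (\ref{eq:S}) holds for $U(t)$. Then it holds for every summand with
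the same constant. The group $U(-t)$ differs from $U(t)$ only by a permutation
of the summands. As in Section 3, it is therefore enough to prove (i) and the
first half of each of (ii), (iii) and (iv).

\medskip
(P1) Condition (i).

Use (M1) with $f=\chi_{[0,L]}$ and $L\ge2\ell$. Then $k_{00}^+*f=\ell/2$ on
$[\ell,L]$. So (\ref{eq:test}) gives (\ref{eq:scale}), and (i) follows as
before.

\medskip
(P2) Condition (ii).

Use (M2) with $f=\chi_{[0,1]}$. For $1\le i\le N$ we have $k_{i0}^+*f\ge1/2$ on
$[i,i+1]$. Letting $N\to\infty$ in (\ref{eq:test}), we see that the sequence
$(1+i)^{-\sigma(1-2a)}$ belongs to $\ell^q$. This is the first half of (ii).

\medskip
(P3) Condition (iii).

If $\sigma<1$, then (iii) is automatic, since $\alpha+\beta\le\sigma<1$. If
$\sigma>1$, use (M3) with $f=\chi_{[0,2^N]}$. For $1\le i\le N-2$, the function
$k_{i0}$ is supported in $[0,2^{N-1}]$, and its integral is
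$\int e_0\int e_i=2^{i/2}$. Hence
\[
 m_i^{a-1/2}\,k_{i0}^+*f(t)=2^{i(2\sigma-1)(a-1/2)+i/2}=2^{i\kappa},
 \qquad2^{N-1}\le t\le2^N.
\]
So (\ref{eq:test}) gives (\ref{eq:kappa}) with $j_0=2$, and
Lemma~\ref{lem:kappa} applies.

\medskip
(P4) Condition (iv).

Let $\alpha=0$, so that $\beta=\sigma(1-a-b)$. Denote by $x_j$ the point $0$ of
the summand (M1) with $\ell=2^j$. Its measure is $2^{j\sigma}$. Put
\[
 F(s)=\sum_{j=2}^{N+1}2^{-j(1+\sigma a)}
 \chi_{[-2^{j-1},-2^{j-2})}(s)\,\chi_{\{x_j\}}.
\]
The terms have disjoint supports in time. The $L^{\tilde q'}L^{\tilde r'}$ norm
of the $j$-th term is comparable to
\[
 2^{-j(1+\sigma a)}\,2^{j(1-\beta)}\,2^{j\sigma(1-b)}=1.
\]
Thus $\|F\|_{L^{\tilde q'}L^{\tilde r'}}\approx N^{1-\beta}$.

For $0\le t\le1$ and $s$ in the $j$-th interval we have
$0<t-s\le\frac34\,2^j$. Therefore
\[
 TF(t,x_j)=2^{-j(1+\sigma a)}\int_{-2^{j-1}}^{-2^{j-2}}
 \big(1-2^{-j}(t-s)\big)\,ds\gtrsim2^{-j\sigma a}.
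\]
It follows that $\|TF(t)\|_{L^r}\gtrsim N^a$ for $0\le t\le1$. Hence
$a\le1-\beta$. \hfill$\Box$

\subsection{Proof of Theorem~\ref{thm:main}: The Sufficiency}

Let $U(t)$ be $\sigma$-dispersive and assume (i)--(iv). By (ii), $a,b\le1/2$.
We also have $\beta<1$. Indeed, if $\beta=1$, then $\alpha=0$ by (i), and $a=0$
by (iv). But (ii) and (\ref{eq:acc}) then give $b<a$, which is impossible. In
the same way $\alpha<1$.

So $\tilde q'$, $\tilde r'$, $q'$ and $r'$ are all finite. By density and
duality, it suffices to consider functions $F$ and $G$ that are finite linear
combinations of characteristic functions of sets $I\times E$, where $I$ is a
bounded interval and $\mu(E)<\infty$. We distinguish three cases. The first is
the new one.

\subsubsection{The Case $\alpha,\beta>0$ and $\alpha+\beta=1$}

Here $\tilde q'=q$ and $1<q<\infty$. By (i) and (iii) we have $\sigma>1$. By
(ii), (iii) and (\ref{eq:acc}),
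\[
 0<a,b<\tfrac12,\qquad\sigma(a-b)<\min\{a,\beta\},\qquad
 \sigma(b-a)<\min\{b,\alpha\}.
\]
For a small $\eta>0$, define $p_1$ and $p_2$ by
\[
 \frac1{p_1}=1-\sigma(a-b)_+-2\sigma\eta,\qquad
 \frac1{p_2}=1-\sigma(b-a)_+-2\sigma\eta.
\]
All the inequalities above are strict. So we can fix $\eta$ such that
\begin{equation}\label{eq:p12}
 1<p_1<\min\{2,q\},\qquad1<p_2<\min\{2,q'\},
\end{equation}
and such that each of the four points $(a_1,b_1)=(a\pm\eta,b\pm\eta)$ satisfies
\[
 0<a_1,b_1<\tfrac12,\qquad\sigma|a_1-b_1|\le\max\{a_1,b_1\}.
\]

First, we bound the convolution in time by maximal functions. Let $(a_1,b_1)$ be
one of the four points. Write $\varphi(t)=\|F(t)\|_{L^{1/(1-b_1)}}$ and
$\psi(t)=\|G(t)\|_{L^{1/(1-a_1)}}$. Since $\sigma(1-a-b)=1$, we have
\[
 \gamma:=1-\sigma(1-a_1-b_1)=\sigma(a_1-a)+\sigma(b_1-b).
\]
If $a_1\ge b_1$, then $1/p_1\le1-\sigma(a_1-b_1)$, and Lemma~\ref{lem:local}
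gives
\[
 \|T_jF(t)\|_{L^{1/a_1}}\lesssim2^{j\gamma}M_{p_1}\varphi(t).
\]
If $a_1<b_1$, the same lemma for the family $U(-t)$ gives
\[
 \|T_j^*G(t)\|_{L^{1/b_1}}\lesssim2^{j\gamma}M_{p_2}\psi(t).
\]
We have $\varphi\le M_{p_1}\varphi$ and $\psi\le M_{p_2}\psi$ almost everywhere.
So in both cases
\begin{equation}\label{eq:max}
 |\langle T_jF,G\rangle|\lesssim
 2^{j\gamma}\int_{\bbR}M_{p_1}\varphi(t)\,M_{p_2}\psi(t)\,dt.
\end{equation}

Next, we decompose in the inner variable. For each $t$, apply
Lemma~\ref{lem:level} to $F(t)$ with the exponent $b$, and to $G(t)$ with the
exponent $a$. We obtain finite sums $F=\sum_mF_m$ and $G=\sum_lG_l$ of functions
of the same type as $F$ and $G$. We also obtain step functions $\varphi_m$ and
$\psi_l$ such that
\begin{align}
 \|F_m(t)\|_{L^{1/(1-b_1)}}&\le2^{m(b-b_1)}\varphi_m(t),&
 \|(\varphi_m(t))_m\|_{\ell^2}&\lesssim\|F(t)\|_{L^{\tilde r'}},
 \label{eq:Fm}\\
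 \|G_l(t)\|_{L^{1/(1-a_1)}}&\le2^{l(a-a_1)}\psi_l(t),&
 \|(\psi_l(t))_l\|_{\ell^2}&\lesssim\|G(t)\|_{L^{r'}}.\label{eq:Gl}
\end{align}
These decompositions do not depend on $(a_1,b_1)$. Applied to $F_m$ and $G_l$,
(\ref{eq:max}) gives
\[
 |\langle T_jF_m,G_l\rangle|\lesssim
 2^{(b_1-b)(\sigma j-m)+(a_1-a)(\sigma j-l)}
 \int_{\bbR}M_{p_1}\varphi_m\,M_{p_2}\psi_l\,dt.
\]
For each $(j,m,l)$, choose the signs in $(a_1,b_1)$ so that the exponent equals
$-\eta|m-\sigma j|-\eta|l-\sigma j|$. Summing, we get
\[
 |\langle TF,G\rangle|\lesssim\int_{\bbR}\sum_j
 \Big(\sum_m2^{-\eta|m-\sigma j|}M_{p_1}\varphi_m(t)\Big)
 \Big(\sum_l2^{-\eta|l-\sigma j|}M_{p_2}\psi_l(t)\Big)\,dt.
\]

Finally, we sum at each fixed time. The matrix $(2^{-\eta|m-\sigma j|})_{j,m}$
has bounded row sums and column sums, so it is bounded on $\ell^2$. The
Cauchy--Schwarz inequality in $j$ and H\"older's inequality in $t$ give
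\[
 |\langle TF,G\rangle|\lesssim
 \big\|(M_{p_1}\varphi_m)_m\big\|_{L^q_t\ell^2}\,
 \big\|(M_{p_2}\psi_l)_l\big\|_{L^{q'}_t\ell^2}.
\]
By (\ref{eq:p12}), Proposition~\ref{prop:FS} applies to both factors. Together
with (\ref{eq:Fm}) and (\ref{eq:Gl}), it gives
\[
 |\langle TF,G\rangle|\lesssim
 \|F\|_{L^q_tL^{\tilde r'}_x}\|G\|_{L^{q'}_tL^{r'}_x},
\]
which is (\ref{eq:S}).

\subsubsection{The Case $\alpha,\beta>0$ and $\alpha+\beta<1$}

This case is due to Foschi. We give a short proof by Hedberg's method
\cite{Hedberg}.

By duality we may assume that $a\ge b$. By (iii), Lemma~\ref{lem:local} applies
with $1/p=1-\sigma(a-b)$. By (ii) and (\ref{eq:acc}), we have $p<\tilde q'$.
Write $\varphi(t)=\|F(t)\|_{L^{\tilde r'}}$. Then
\[
 \|T_jF(t)\|_{L^r}\lesssim2^{j(1-\alpha-\beta)}
 \min\big\{M_p\varphi(t),\ 2^{-j(1-\beta)}\|\varphi\|_{L^{\tilde q'}}\big\}.
\]
Since $1-\alpha-\beta>0$ and $\alpha>0$, the sum over $j$ consists of two
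convergent geometric series. Hence
\[
 \|TF(t)\|_{L^r}\lesssim
 \big(M_p\varphi(t)\big)^{\theta}\|\varphi\|_{L^{\tilde q'}}^{1-\theta},
 \qquad\theta=\frac{\alpha}{1-\beta}=\frac{\tilde q'}{q}.
\]
Take the $L^q$ norm in $t$. Since $M_p$ is bounded on $L^{\tilde q'}$,
(\ref{eq:S}) follows.

\subsubsection{The Case $\alpha=0$ or $\beta=0$}

By duality we may assume that $\alpha=0$. Then $\beta=\sigma(1-a-b)$. There are
two subcases.

\medskip
(B1) $a=1/2$.

Here $\beta=\sigma(1/2-b)$. We have $\beta\le1/2$ by (iv), and
$(\sigma,b)\ne(1,0)$ by (iii). So (\ref{eq:S}) follows from (\ref{eq:disp}) and
Proposition~\ref{prop:KT}, applied to $F\chi_{(-\infty,t)}$.

\medskip
(B2) $a<1/2$.

Here $\beta>0$. So (ii) and (\ref{eq:acc}) give $b<a$ and $\sigma(a-b)<\beta$.
We also have $\sigma(a-b)<a$. This is clear for $\sigma<1$, and it follows from
(iii) for $\sigma=1$. For $\sigma>1$, condition (iv) reads
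$\sigma b\ge(\sigma-1)(1-a)$, and the right side is larger than $(\sigma-1)a$.

Consequently, for a small $\eta>0$, Lemma~\ref{lem:local} applies to both points
$(a_1,b)=(a\pm\eta,b)$ with $p=\tilde q'$. Fix $t$, and let $d_j$ be the norm of
$F$ in $L^{\tilde q'}(I_j(t);L^{\tilde r'})$. Then
\[
 \|T_jF(t)\|_{L^{1/a_1}}\lesssim2^{j\sigma(a_1-a)}d_j.
\]
Let $g$ be a simple function on $X$ whose support has finite measure. Let $g_l$
and $c_l$ be given by Lemma~\ref{lem:level} with the exponent $a$. Choosing the
better of the two values of $a_1$ for each $(j,l)$, we get
\[
 |\langle TF(t),g\rangle|\lesssim\sum_{j,l}2^{-\eta|l-\sigma j|}d_jc_l
 \lesssim\|d\|_{\ell^r}\|c\|_{\ell^{r'}}\lesssim\|d\|_{\ell^r}\|g\|_{L^{r'}}.
\]
By (iv) we have $\tilde q'\le r$. Hence
$\|d\|_{\ell^r}\le\|d\|_{\ell^{\tilde q'}}\le\|F\|_{L^{\tilde q'}L^{\tilde r'}}$.
The bound is uniform in $t$, so (\ref{eq:S}) holds.

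\medskip
This finishes the proof of Theorem~\ref{thm:main}. With Section 3, it also
proves Theorem~\ref{thm:nonelliptic} and Corollary~\ref{cor:elliptic}. The
displayed inequality in the corollary is the case $a=b=(n-2)/(2n)$,
$\beta=1-\alpha$, $0<\alpha<1$. \hfill$\Box$

\end{document}
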